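\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate]{label=(\roman*),leftmargin=0.8cm}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\MA}{MA}
\renewcommand{\phi}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\mft}{\mathfrak{t}}

\title{Extremal K\"ahler metrics on blowups of K-semistable manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compact K\"ahler manifold is K-semistable if and only if its blowup at some fixed finite set of points admits constant scalar curvature K\"ahler metrics with arbitrarily small exceptional divisors. In the projective case, sufficiently many general points will do. This follows from a criterion for weighted points on any relatively K-semistable manifold: the blowup admits extremal metrics if the points are stable, and does not if they are unstable. No canonical metric is assumed to exist on the manifold or on a degeneration of it.
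\end{abstract}

\maketitle

\section{Introduction}

The existence of a \emph{constant scalar curvature K\"ahler (cscK) metric}, or of an \emph{extremal metric}, is governed by the growth of the Mabuchi functional \cite{CC,He}. For polarised manifolds, the existence of a cscK metric is now also known to be equivalent to a uniform version of K-stability \cite{Tr}. At the boundary of this theory lie the \emph{K-semistable} manifolds. They need not carry a canonical metric, and outside the Fano case little is known about their geometry \cite{TZ}.

Blowing up is a natural way to try to leave this boundary. Arezzo--Pacard showed that the blowup of a cscK manifold at suitably balanced points is again cscK when the exceptional divisors are small \cite{AP1,AP2}. This was extended to extremal metrics, and related to geometric invariant theory, by Arezzo--Pacard--Singer, Stoppa and Sz\'ekelyhidi \cite{APS,St,Sz1,Sz2}. Boucksom--Jonsson--Trusiani gave a variational approach when the relative Mabuchi functional is coercive \cite{BJT}. Small blowups of K-unstable manifolds are K-unstable, so the problem that remains is the semistable one. It was taken up by Dervan--Sektnan \cite{DS}, who treated projective manifolds degenerating to a \emph{smooth extremal} manifold with unobstructed deformations.

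A K-semistable manifold need not have such a degeneration. The K-polystable degeneration of a Fano manifold can be singular. Tian--Zhang have even found a K-semistable toric surface whose Mabuchi functional is unbounded below \cite{TZ}, which rules out a smooth cscK degeneration \cite{To}. In such cases there is no metric to glue and no coercivity to perturb. Here we treat all K-semistable manifolds.

We fix the following notation. Let $X$ be a compact connected K\"ahler manifold of dimension $n\geq 2$ with a K\"ahler class $\alpha$. Given distinct points $p_1,\dots,p_N$ and weights $a_i>0$, let $\pi:Y\to X$ be the blowup, with exceptional divisors $E_i$, and put
$$\alpha_\e=\pi^*\alpha-\e\sum_i a_i[E_i].$$
We use K-semistability in its energy form, Definition \ref{def:ss}, which makes sense for all K\"ahler classes. When $\alpha=c_1(L)$ it is equivalent to the usual algebraic notion, by work of Li and Trusiani \cite{Li22,Tr}; see \cite[Corollary 2.3]{TZ}.

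\begin{theorem}\label{thm:A}
The following are equivalent:
\begin{enumerate}
\item $(X,\alpha)$ is K-semistable;
\item there are points $p_1,\dots,p_N$ such that, with all $a_i=1$, $(Y,\alpha_\e)$ admits a cscK metric for all $0<\e\ll1$;
\item there are points and weights such that $(Y,\alpha_\e)$ admits a cscK metric for a sequence $\e\to0$.
\end{enumerate}
If $(X,\alpha)$ is K-semistable and $X$ is projective, then for every sufficiently large $N$, (ii) holds for all $N$-tuples in a nonempty Zariski open subset of $X^N$.
\end{theorem}

The points do not depend on $\e$. Thus a class is K-semistable exactly when it pulls back to the endpoint of a segment of cscK classes $\alpha_\e$ on one blowup. This contrasts with the cscK birational models of Sj\"ostr\"om Dyrefelt \cite{SD}, which need no stability hypothesis and use adiabatic classes of a Lefschetz pencil.

Our second result says which points work. Let $T$ be either the trivial group or a maximal compact torus of reduced automorphisms fixing the $p_i$. On a relatively K-semistable manifold we consider the \emph{null rays}, namely the $T$-invariant geodesic rays orthogonal to $T$ along which the Mabuchi functional has slope zero. Each point $p$ has a weight $\wt_p(u)$ with respect to each null ray $u$, generalising the Hilbert--Mumford weight (Definition \ref{def:wt}).

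\begin{theorem}\label{thm:B}
Suppose $(X,\alpha)$ is K-semistable relative to $T$.
\begin{enumerate}
\item If $\sum_i a_i^{n-1}\wt_{p_i}(u)>0$ for every null ray $u$, then $(Y,\alpha_\e)$ admits an extremal metric for all $0<\e\ll1$.
\item If $\sum_i a_i^{n-1}\wt_{p_i}(u)<0$ for some null ray $u$, then for all $0<\e\ll1$ it admits no extremal metric.
\end{enumerate}
When $T$ is trivial, ``extremal'' is to be read as ``cscK''.
\end{theorem}

We do not decide the borderline case, where the smallest total weight is zero. There higher order terms in $\e$ enter, and for one point on the manifolds they consider, these are analysed in \cite{Sz2,DS}.

For Fano manifolds the null rays are algebraic, and the criterion becomes effective.

\begin{theorem}\label{thm:C}
Let $X$ be a K-semistable Fano manifold and $\alpha=c_1(X)$. Let $X_0$ be its K-polystable degeneration, and let $d$ be the dimension of the full flag variety of $\Aut_0(X_0)$. If $N>(n+1)d$, then the blowup of $X$ at $N$ very general points, with all $a_i=1$, admits cscK metrics in $\alpha_\e$ for all $0<\e\ll 1$. In particular, one point suffices if $\Aut_0(X_0)$ is a torus.
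\end{theorem}

The case where $X_0$ is smooth and $\Aut_0(X_0)\cong\mathbb C^*$ is due to Dervan--Sektnan \cite{DS}. Since $\Aut_0(X_0)$ has rank at most $n$, the number of points in Theorem \ref{thm:C} can be taken to depend only on $n$. We do not know whether this is so in Theorem \ref{thm:A}.

The main new ingredient is a Monge--Amp\`ere equation which transfers potentials between $X$ and $Y$, however degenerate they are. It changes the Mabuchi functional by an explicit term of order $\e^{n-1}$, with an error of order $\e^n$ times the size of the potential. This is an analytic counterpart of Stoppa's expansion of the Donaldson--Futaki invariant \cite{St}, which concerns one fixed test configuration. We outline the approach in Section 2.

\section{The main argument}

\subsection{Preliminaries}
Let $(Z,\omega)$ be a compact K\"ahler manifold of dimension $n$, with $V=\int\omega^n$. Let $T$ be a compact torus of reduced automorphisms preserving $\omega$ and a smooth volume form $\Omega$. We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$, $\omega_\phi=\omega+dd^c\phi$, $\Delta_\phi=\tr_{\omega_\phi}dd^c$ and $\Ric\Omega=-dd^c\log\Omega$. The space of smooth $T$-invariant K\"ahler potentials is $\cH$, and $\bar S$ is the average of the scalar curvature $S$.

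For $\eta\in\mft=\operatorname{Lie}T$, let $h^\eta_\phi=h^\eta_0+d^c\phi(\eta)$ be its Hamiltonian for $\omega_\phi$, with integral zero. Its range is independent of $\phi$. So are the inner product $\langle\eta,\zeta\rangle=\int h_\phi^\eta h_\phi^\zeta\omega_\phi^n$ and the element $\xi\in\mft$ defined by $\langle\xi,\eta\rangle=\int S(\omega_\phi)h^\eta_\phi\omega_\phi^n$.

Let $\E$, $\E^\theta$ and $\E_\eta$ be the functionals vanishing at $0$ whose differentials are $\omega_\phi^n$, $n\theta\wedge\omega_\phi^{n-1}$ and $h^\eta_\phi\omega_\phi^n$, where $\theta$ is a closed $(1,1)$-form. Explicitly,
$$\E(\phi)=\frac1{n+1}\sum_{j=0}^n\int\phi\,\omega_\phi^j\wedge\omega^{n-j},\qquad \E^\theta(\phi)=\sum_{j=0}^{n-1}\int\phi\,\theta\wedge\omega_\phi^j\wedge\omega^{n-1-j}.$$
The entropy, the Mabuchi functional and the relative Mabuchi functional are
$$H(\phi)=\int\log\frac{\omega_\phi^n}{\Omega}\,\omega_\phi^n,\qquad M=H-\E^{\Ric\Omega}+\bar S\E,\qquad M_T=M+\E_\xi.$$
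We measure potentials by
$$\tau(\phi)=\sup\phi-\E(\phi)/V,\qquad J=\E^\omega-n\E,\qquad I(\phi,\psi)=\int(\phi-\psi)(\omega_\psi^n-\omega_\phi^n).$$
These are nonnegative, with $\frac1{n+1}I(\phi,0)\leq J(\phi)\leq I(\phi,0)$ and $C^{-1}\tau-C\leq J\leq C\tau$. If $\Ric\Omega\geq-A\omega$, then normalising $\sup\phi=0$ in the formulae above gives
\begin{equation}\label{eq:lower}
M\geq H-C\tau,\qquad |\E_\eta|\leq C|\eta|\tau,
\end{equation}
where $C$ depends only on $n$ and on bounds for $A,V,\bar S$ and the Hamiltonians.

Write $\eta\cdot\phi$ for the time one solution of $\dot\phi_t=h^\eta_{\phi_t}$ starting at $\phi$. Then $\omega_{\eta\cdot\phi}$ is the pullback of $\omega_\phi$ by the flow of a holomorphic vector field depending linearly on $\eta$, and
\begin{equation}\label{eq:action}
\E_\zeta(\eta\cdot\phi)=\E_\zeta(\phi)+\langle\eta,\zeta\rangle,\qquad M_T(\eta\cdot\phi)=M_T(\phi).
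\end{equation}

We use the continuity method in the following form.

\begin{theorem}[Chen--Cheng \cite{CC}, He \cite{He}]\label{thm:path}
Let $T$ be trivial or maximal. There is an $s_*\geq0$ such that for each $s>s_*$ the equation
\begin{equation}\label{eq:path}
S(\omega_\phi)-\bar S-h^\xi_\phi=s(\tr_{\omega_\phi}\omega-n)
\end{equation}
has a solution $\phi_s\in\cH$, which minimises $M_T+sJ$. If $H(\phi_s)$ stays bounded as $s\downarrow s_*$, then $s_*=0$ and \eqref{eq:path} has a solution with $s=0$.
\end{theorem}

For $s>0$ the solution is unique up to constants, which accounts for its invariance under all of $T$. A solution with $s=0$ is an extremal metric, cscK if $T$ is trivial, and it minimises $M_T$ \cite{BB}. If $T$ is maximal, every extremal metric is of this form up to an automorphism, by Calabi's theorem.

All of these functionals extend to invariant potentials of finite energy, with the metric $d_1$. We use the following facts \cite{BB,BBEGZ,BDL,He}. The functionals $\E,\E^\theta,\E_\eta$ are continuous and $M$ is lower semicontinuous. Along weak geodesics $\E$ and $\E_\eta$ are affine and $M$ is convex. Limits of weak geodesics are weak geodesics. Potentials with supremum zero and bounded entropy form a relatively compact set. For the basic theory of Monge--Amp\`ere equations we refer to \cite{GZ}.

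\subsection{Null rays and weights}
We now return to $X$, with an invariant K\"ahler form $\omega\in\alpha$.

\begin{definition}\label{def:ss}
We say $(X,\alpha)$ is \emph{K-semistable relative to $T$} if $M_T+\delta J$ is bounded below on $\cH$ for every $\delta>0$. It is \emph{K-semistable} if this holds for $T$ trivial.
\end{definition}

By convexity and the compactness just recalled, this says that $M_T$ has nonnegative slope along every invariant finite energy geodesic ray.

For each $p\in X$ fix coordinates $z$ centred at $p$ and defined for $|z|<2$. We choose them uniformly in $p$, for instance by translating the charts of a finite atlas. Let $B(p,r)=\{|z|<r\}$, and let $g_p$ be uniformly bounded local potentials of $\omega$.

Suppose $(u_t)$ is a weak geodesic, Lipschitz in $t$ for the uniform norm. Then $(u_{\operatorname{Re}\zeta}+g_p)(e^{-R\zeta}z)$ is plurisubharmonic (psh) in $(\zeta,z)$. Taking the supremum over $|z|<1$, we see that for each $R>0$
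\begin{equation}\label{eq:convex}
t\longmapsto\sup_{B(p,e^{-Rt})}(u_t+g_p)\quad\text{is convex.}
\end{equation}

\begin{definition}\label{def:wt}
A \emph{null ray} is a $T$-invariant weak geodesic ray $u=(u_t)_{t\geq0}$, with $-\Lambda t\leq u_t\leq0$ for some $\Lambda$, such that for all $t\geq 0$ and $\eta\in\mft$
$$\sup u_t=0,\qquad \E(u_t)=-Vt,\qquad\E_\eta(u_t)=0,\qquad M(u_t)\leq M(0).$$
Its \emph{weight} at $p$ is the decreasing limit $\wt_p(u)=\lim_{R\to\infty}\wt_{p,R}(u)$, where
$$\wt_{p,R}(u)=1+\lim_{t\to\infty}\frac1t\sup_{B(p,e^{-Rt})}u_t.$$
\end{definition}

The choice of coordinates is immaterial, by Lemma \ref{lem:ball}(i) below. If $u$ is generated by a holomorphic vector field with Hamiltonian $h$ of integral zero, then $\wt_p(u)=h(q)/\max h$, where $q$ is the specialisation of $p$. So we recover the weight appearing in \cite{St,Sz1,DS}.

\subsection{Outline}
The effect of the points on the Mabuchi functional has size $\e^{n-1}\tau$. On a semistable manifold there is no coercivity to absorb errors, so every error has to be smaller than this.

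\subsubsection{Step 1: estimates linear in the entropy}
If $(Y,\alpha_\e)$ has no extremal metric, the continuity method gives potentials $\phi$ with $\tau(\phi)\to\infty$ and Mabuchi functional bounded above. We show that $\osc\phi$ and the logarithm of the $L^2$ norm of the volume form are $O(\tau)$, uniformly in $\e$.

\subsubsection{Step 2: transfer of potentials}
Let $G$ have logarithmic poles of weight $a_i$ at the $p_i$. We relate $\phi$ to a potential $\psi$ on $X$ through a smoothing of the equation
$$\omega_\psi^n=e^{\psi-\phi-\e G}\omega_\phi^n.$$
The maximum principle gives $\psi\geq\phi+\e G$. The difference of the two volume forms is therefore positive, and its mass is $O(\e^n)$ for cohomological reasons. We show that these two signs force all the energy terms to agree up to $O(\e^n\tau)$.

\subsubsection{Step 3: null rays}
As $\e\to0$, the geodesics from $0$ to $\psi$ converge to a null ray of nonpositive total weight. This proves Theorem \ref{thm:B}(i), and solving the same equation for $\phi$ proves (ii). Finally, the estimates of Step 1 bound all null rays uniformly. This lets us choose finitely many points whose total weight is positive on all of them.

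\section{Estimates linear in the entropy}

Fix $Z$, $\Omega$, a K\"ahler form $\omega_*$ and $V_0>0$. The constants in this section are uniform over K\"ahler forms $\omega\leq\omega_*$ with $V\geq V_0$, and may depend on the Lebesgue exponents. Norms are taken with respect to $\Omega$.

We use two standard uniform estimates. The first is Skoda's: there is a $\beta\in(0,1)$ with
\begin{equation}\label{eq:skoda}
\int e^{\beta(\sup v-v)}\Omega\leq C\quad\text{for all $\omega_*$-psh $v$.}
\end{equation}
The second is Ko\l odziej's, in the uniform form of \cite[Theorem A]{DGG}: if $\omega_\rho^n=g\Omega$ and $\|g\|_{q}\leq B$ with $q>1$, then $\osc\rho\leq C(q,B)$.

The arguments below compare with an auxiliary Monge--Amp\`ere equation, in the manner of Chen--Cheng, Guo--Phong--Tong and Guedj--Lu \cite{CC,GPT,GL}. What matters for us is the form of the constants.

\subsection{Uniform bounds}

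\begin{lemma}\label{lem:osc}
If $\phi$ is a smooth K\"ahler potential, $\omega_\phi^n=f\Omega$ and $q>1$, then $\osc\phi\leq C(1+\log^+\|f\|_q)$.
\end{lemma}

\begin{proof}
Assume $\sup\phi=0$ and fix $1<q'<q$. For a small fixed $\delta>0$, the function $g=fe^{-\delta\phi}$ has $\|g\|_{q'}\leq C\|f\|_q$, by H\"older's inequality and \eqref{eq:skoda}. Solve
$$\omega_\rho^n=\big(c\,g/\|g\|_{q'}+c'\big)\Omega,$$
where $c>0$ is a small uniform constant and $c'>0$ fixes the mass. Then $\osc\rho\leq C$. At a minimum $x$ of $\phi-\rho$ we have $f\geq cg/\|g\|_{q'}$, so $\phi(x)\geq-\delta^{-1}\log(\|g\|_{q'}/c)$. Finally $\phi\geq\phi(x)-\osc\rho$.
\end{proof}

\begin{lemma}\label{lem:L2}
Let $\omega_\phi^n=e^F\Omega$, let $\chi$ be smooth and $\omega$-psh with $\sup\chi=0$, and let $0\leq s\leq\beta/4$. Suppose
$$\Delta_\phi(F+s\chi)\geq-A(1+\tr_{\omega_\phi}\omega).$$
Then $\log\|e^F\|_2\leq C(1+|H(\phi)|)$, where $C$ also depends on $A$.
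\end{lemma}

\begin{proof}
Assume $\sup\phi=0$. Put $\delta=\beta/4$ and $\Psi=F+s\chi-(A+\delta)\phi$, so that $\Delta_\phi\Psi\geq-C+\delta\tr_{\omega_\phi}\omega$. Let $k=\log(e+e^\Psi)$ and let $\bar k$ be its mean with respect to $\omega_\phi^n$. We have $k\leq 2+F^++C|\phi|$, and Young's inequality gives $\beta|\phi|e^F\leq Fe^F+e^{-\beta\phi}$. Hence $\bar k\leq C(1+|H(\phi)|)$.

Solve $\omega_\rho^n=(k/\bar k)\omega_\phi^n$ with $\sup\rho=0$. At a maximum of $\Psi+\delta\rho$,
$$0\geq-C+\delta\tr_{\omega_\phi}\omega_\rho\geq-C+\delta n(k/\bar k)^{1/n},$$
so $\Psi\leq k\leq C\bar k$ there. Thus $\Psi+\delta\rho\leq C\bar k$ everywhere, which gives $F\leq C\bar k-\delta\rho-s\chi$. We conclude by Cauchy--Schwarz and \eqref{eq:skoda}.
\end{proof}

\subsection{Pointwise control}
For $K\geq2$, we say a smooth K\"ahler potential $\phi$ is \emph{$K$-controlled in $L^q$} if $\|\phi\|_\infty\leq K$ and $\|\omega_\phi^n/\Omega\|_q\leq e^K$.

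\begin{lemma}\label{lem:dom}
Let $\phi$ be $K$-controlled in $L^q$, and let $v$ be continuous and $\omega$-psh with $\|v\|_\infty\leq2K$. Then
$$\sup(v-\phi)\leq\log\int e^{v-\phi}\omega_\phi^n+C\log K.$$
\end{lemma}

\begin{proof}
By Richberg's theorem we may assume $v$ is smooth. Let $m=V^{-1}\int e^{v-\phi}\omega_\phi^n$ and solve $\omega_\rho^n=m^{-1}e^{v-\phi}\omega_\phi^n$. Lemma \ref{lem:osc} gives $\osc\rho\leq CK$. Put $\delta=1/K$. At a maximum $x$ of $(1-\delta)v+\delta\rho-\phi$ we have $\omega_\phi\geq\delta\omega_\rho$, so $(v-\phi)(x)\leq\log m+n\log K$. Everywhere, $v-\phi\leq(v-\phi)(x)+\delta\osc(\rho-v)$.
\end{proof}

The next lemma concerns the fixed manifold $(X,\omega)$. It is a weak but quantitative form of Ko\l odziej's H\"older estimate \cite{Ko}, proved with the regularisation of B\l ocki--Ko\l odziej \cite{BK}.

\begin{lemma}\label{lem:ball}
Let $K\geq2$, let $p\in X$ and let $r$ be small.
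\begin{enumerate}
\item Let $\psi$ be $\omega$-psh with $\|\psi\|_\infty\leq K$. The suprema and means of $\psi$ over coordinate balls about $p$ of radius comparable to $r$ all agree up to $CK/|\log r|$.
\item If $\psi$ is $K$-controlled in $L^q$ and $r\leq e^{-CK}$, then
$$\sup_{B(p,r)}\psi\leq\psi(p)+CK^2/|\log r|+C\log K.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The function $m(r)=\sup_{B(p,r)}(\psi+g_p)$ is convex in $\log r$ and bounded by $CK$. So for fixed $c\geq3$ we have $m(cr)-m(r)\leq CK/|\log r|$. Choose a point of $\overline{B(p,r)}$ where $\psi+g_p\geq m(r)$. The submean value inequality on the ball of radius $2r$ about this point shows that the nonnegative function $m(cr)-\psi-g_p$ has mean at most $4^n(m(cr)-m(r))$ over $B(p,r)$. This proves (i), since $g_p$ varies by $O(r)$ and a ball in one chart lies between two comparable balls in another.

(ii) Take finitely many charts of radius $4$ whose unit balls cover $X$, with potentials $g_j$. On the ball $U_j$ of radius $2$, let $v_j(z)$ be the mean of $\psi+g_j$ over the Euclidean ball of radius $r$ about $z$, minus $g_j(z)$. Then $v_j\geq\psi$ is continuous and $\omega$-psh, and $\int_{U_j}(v_j-\psi)\Omega\leq CKr$ by Fubini's theorem. By (i), $v_j(z)$ is within $\kappa=CK/|\log r|$ of $\sup_{B(z,r)}\psi$.

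Choose fixed smooth functions $-1\leq\chi_j\leq0$, equal to $0$ on the unit ball and to $-1$ near $\partial U_j$. Then
$$v=\max_j(v_j+3\kappa\chi_j)$$
is a continuous $(1+C\kappa)\omega$-psh function on $X$, and $v(p)\geq\sup_{B(p,r)}\psi-\kappa$. The set $\{v>\psi+1\}$ has volume at most $CKr$. So for $r\leq e^{-CK}$ we have $\|v\|_\infty\leq2K$ and
$$\int e^{v-\psi}\omega_\psi^n\leq eV+e^{4K}(CKr)^{1-1/q}\leq C.$$
Now apply Lemma \ref{lem:dom} to $v/(1+C\kappa)$, which differs from $v$ by at most $C\kappa K$.
\end{proof}

\section{Transferring potentials between a manifold and its blowup}

\subsection{The geometric setup}
In this section and the next, $\e$ is small, and constants may depend on the points and weights but not on $\e$ or $K$. We suppress $\pi^*$.

Take the coordinates at $p_i$ so that $T$ acts unitarily. Let $G_i\leq0$ be $\log|z|^2$ times a radial cutoff which is supported in $|z|<1$ and equals one near $p_i$. On $Y$ we have $dd^cG_i=\gamma_i+[E_i]$, where $\gamma_i\geq-C\omega$ is smooth. Put
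$$G=\sum a_iG_i,\qquad G_0=\sum G_i,\qquad\gamma=\sum a_i\gamma_i,\qquad D=\sum a_i[E_i].$$
Fix $b>0$ such that $b\omega+\gamma$ is K\"ahler on $Y$. Our reference data on $Y$ are
\begin{equation}\label{eq:ref}
\omega_\e=\omega+\e\gamma=(1-b\e)\omega+\e(b\omega+\gamma)\in\alpha_\e,\qquad\Omega_Y=e^{-(n-1)G_0}\Omega.
\end{equation}
Here $\Omega_Y$ is a smooth volume form, and
$$\Ric\Omega_Y=\Ric\Omega+(n-1)\sum\gamma_i\geq-C\omega_\e.$$
This lower bound also plays a key role in \cite{BJT}. It follows that \eqref{eq:lower} holds on $Y$ uniformly in $\e$, as do Lemmas \ref{lem:osc}--\ref{lem:dom}. The volume and average scalar curvature of $\alpha_\e$ are
\begin{equation}\label{eq:Sbar}
V_\e=V-\e^n\sum a_i^n,\qquad\bar S_\e=\bar S-\frac{n(n-1)}V\e^{n-1}\sum a_i^{n-1}+O(\e^n).
\end{equation}

We write $\cH_\e$ for the invariant K\"ahler potentials of $\omega_\e$, and mark functionals on $Y$ with a superscript. From now on $\phi\in\cH_\e$ and $\psi\in\cH$, so that $\omega_\phi=\omega_\e+dd^c\phi$ and $\omega_\psi=\omega+dd^c\psi$. Set
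$$w=\psi-\phi-\e G,\qquad\text{so that}\qquad\omega_\psi-\omega_\phi=dd^cw+\e D.$$

\begin{definition}
We call $(\psi,\phi)$ a \emph{matched pair of size $K$} if $\|\psi\|_\infty,\|\phi\|_\infty\leq K$ and
$$w\geq0,\qquad\int_Yw\,\omega_\phi^n\leq V+1,\qquad\int_Y(\omega_\phi^n-\omega_\psi^n)^+\leq\e^n.$$
\end{definition}

By \eqref{eq:Sbar}, a matched pair satisfies $\int|\omega_\psi^n-\omega_\phi^n|\leq C\e^n$.

\subsection{Comparing the functionals}
Put $\Theta=\sum_{j=0}^{n-1}\omega_\psi^j\wedge\omega_\phi^{n-1-j}$, so that $(\omega_\psi-\omega_\phi)\wedge\Theta=\omega_\psi^n-\omega_\phi^n$.

\begin{lemma}\label{lem:mixed}
For a matched pair of size $K$,
$$\int_Yw\,(\omega+\omega_\psi)\wedge\Theta\leq C(\e^nK+1).$$
\end{lemma}

\begin{proof}
Let $\vartheta$ be smooth, concave and nondecreasing, with $\vartheta(x)=x$ for $x\leq2K$ and $\vartheta$ constant for $x\geq2K+1$. The function $\tilde w=\vartheta(w)$ is smooth on $Y$, and $0\leq w-\tilde w\leq-\e G$. For $P_j=\omega_\psi^j\wedge\omega_\phi^{n-1-j}$,
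$$\int\tilde w(\omega_\psi-\omega_\phi)\wedge P_j=-\int\vartheta'(w)\,dw\wedge d^cw\wedge P_j+\e\int_D\tilde wP_j\leq C\e^n(K+1).$$
Starting from $\int\tilde w\,\omega_\phi^n\leq V+1$ and summing, we obtain
$$\int\tilde w\,\omega_\psi\wedge\Theta\leq C(\e^nK+1).$$

Next, the signed measure
$$dd^c\tilde w\wedge\Theta=\vartheta'(w)(\omega_\psi^n-\omega_\phi^n)+\vartheta''(w)\,dw\wedge d^cw\wedge\Theta$$
has total mass zero, and its positive part has mass at most $C\e^n$. So its total variation is at most $C\e^n$, and
$$\int\tilde w\,\omega\wedge\Theta=\int\tilde w\,\omega_\psi\wedge\Theta-\int\psi\,dd^c\tilde w\wedge\Theta\leq C(\e^nK+1).$$
The current $\pi_*\Theta$ is closed and positive, of bidimension $(1,1)$, and has bounded mass. By Lelong's monotonicity formula, $\omega\wedge\Theta$ gives $B(p_i,r)$ mass at most $Cr^2$. Hence $\int|G|\,\omega\wedge\Theta\leq C$, and so $\int w\,\omega\wedge\Theta\leq C(\e^nK+1)$. Finally,
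$$\int w\,\omega_\psi\wedge\Theta=\int w\,\omega\wedge\Theta+\int\psi(\omega_\psi^n-\omega_\phi^n)-\e\int_D\psi\,\Theta,$$
and the last two terms are $O(\e^nK)$.
\end{proof}

Let $\phi[E_i]$ be the mean of $\phi$ over $E_i$ with respect to $\sum_{j=0}^{n-1}\omega_\phi^j\wedge\omega_\e^{n-1-j}$, a measure of mass $n(\e a_i)^{n-1}$. Let
$$H_\Omega(\phi)=\int_Y\log(\omega_\phi^n/\Omega)\,\omega_\phi^n$$
be the entropy of $\phi$ relative to the volume form of $X$.

\begin{proposition}\label{prop:compare}
For a matched pair of size $K$, the following hold up to errors bounded by $C(\e^nK+1)$. First, $\E^Y(\phi)=\E(\psi)$, and $\E^Y_\eta(\phi)=\E_\eta(\psi)$ for $|\eta|\leq1$. Second,
$$M^Y(\phi)-M(\psi)=H_\Omega(\phi)-H(\psi)+n(n-1)\e^{n-1}\sum_ia_i^{n-1}\Big(\phi[E_i]-\frac{\E(\psi)}V\Big).$$
\end{proposition}

\begin{proof}
We treat $\E$, $\E^\theta$ and $\E_\eta$ together, where $\theta=\Ric\Omega$. For an arbitrary pair $(\psi,\phi)$, put $\sigma_t=t\omega_\psi+(1-t)\omega_\phi$. It has the smooth Hamiltonian $h_t=h^\eta_\psi-(1-t)d^cw(\eta)$. Let $(P_t,Q_t)$ be one of
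$$(\sigma_t^n,\ n\sigma_t^{n-1}),\qquad(n\theta\wedge\sigma_t^{n-1},\ n(n-1)\theta\wedge\sigma_t^{n-2}),\qquad(h_t\sigma_t^n,\ nh_t\sigma_t^{n-1}).$$
Vary $(\psi,\phi)$ in an invariant direction $(f_1,f_0)$, and write $f_t=tf_1+(1-t)f_0$. Using the identity $d^cf(\eta)\sigma_t^n=n\,dh_t\wedge d^cf\wedge\sigma_t^{n-1}$ in the third case, we have
\begin{equation}\label{eq:var}
\delta P_t=d(d^cf_t\wedge Q_t),\qquad\partial_tP_t=d(d^cw\wedge Q_t)+\e D\wedge Q_t
\end{equation}
as currents. Let $\Phi(\psi,\phi)=\int_0^1\int_YwP_t\,dt$. Since $dw$ is integrable, we may integrate by parts to get
\begin{align*}
\delta\Phi&=\int_0^1\Big(\int_Y(f_1-f_0)P_t-\int_Ydw\wedge d^cf_t\wedge Q_t\Big)dt\\
&=\int_Yf_1P_1-\int_Yf_0P_0-\e\int_0^1\int_Df_tQ_t\,dt.
\end{align*}
On $D$ we have $\sigma_t=(1-t)\omega_\phi$ and $\theta=0$, so $Q_t|_D$ has total variation at most $C\e^{n-1}$.

Now integrate along the segment from $(0,0)$ to our matched pair. The first two terms give the difference of the functionals on $X$ and $Y$, and the last gives $O(\e^nK)$. Also $\Phi(0,0)$ is bounded, and $|\Phi(\psi,\phi)|\leq C(\e^nK+1)$ by Lemma \ref{lem:mixed}.

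In the third case, $h_t$ at $t=0$ differs from the normalised Hamiltonian on $Y$ by a constant. Integrating the second identity in \eqref{eq:var} shows this constant is $O(\e^n)$, so it contributes $O(\e^nK)$. Thus all three functionals agree up to the stated error.

It remains to expand $M^Y$. We have $H^Y(\phi)=H_\Omega(\phi)+(n-1)\int G_0\,\omega_\phi^n$, while $\gamma_i=dd^cG_i-[E_i]$ gives
$$\E^{Y,\gamma_i}(\phi)=\int G_i(\omega_\phi^n-\omega_\e^n)-n(\e a_i)^{n-1}\phi[E_i].$$
The terms $\int G_0\,\omega_\phi^n$ cancel in $M^Y$, leaving
$$M^Y(\phi)=H_\Omega(\phi)-\E^{Y,\theta}(\phi)+\bar S_\e\E^Y(\phi)+n(n-1)\sum_i(\e a_i)^{n-1}\phi[E_i]+O(1).$$
The result follows from \eqref{eq:Sbar}.
\end{proof}

\subsection{Constructing matched pairs}
Put $q=1+\frac1{4n}$.

\begin{proposition}\label{prop:down}
Let $\phi\in\cH_\e$ be $K$-controlled in $L^2$, with $\sup\phi=0$. There is a $\psi\in\cH$, which is $CK$-controlled in $L^q$, such that $(\psi,\phi)$ is a matched pair of size $CK$ and
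$$\sup\psi\geq-C,\qquad H(\psi)\leq H_\Omega(\phi)+C(\e^nK+1),\qquad\psi\leq\phi+C(\e K+\log K).$$
\end{proposition}

\begin{proof}
Let $U$ be a small invariant neighbourhood of the $p_i$, carrying less than half the mass of $\omega_\phi^n$. The form $e^{-\phi-\e G}\omega_\phi^n$ dominates a positive multiple of $\Omega$. So there is a smooth invariant volume form $\nu$ on $X$ with $\nu\leq e^{-\phi-\e G}\omega_\phi^n$, and with equality off $U$. By the Aubin--Yau theorem we can solve
$$\omega_\psi^n=e^\psi\nu.$$
The function $w$ tends to $+\infty$ at the $p_i$. At its minimum $\omega_\psi^n\geq\omega_\phi^n\geq e^{\phi+\e G}\nu$, so $w\geq0$. Integrating this inequality gives $\sup\psi\geq-C$.

As $\phi+\e G\leq0$, we have $\int_{X\setminus U}e^\psi\omega_\phi^n\leq V$, and hence $\int_{X\setminus U}e^{\beta\psi/2}\omega_\phi^n\leq C$. By \eqref{eq:skoda} on $Y$ and the $L^2$ bound, $\int e^{\beta(\sup\psi-\psi)/2}\omega_\phi^n\leq Ce^K$. Cauchy--Schwarz on $X\setminus U$ now gives $\sup\psi\leq CK$.

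Write $\omega_\phi^n=f\Omega_Y$ and $\omega_\psi^n=f_\psi\Omega$. Then
$$\int_Xf_\psi^q\Omega\leq e^{CK}\int_Yf^qe^{-q\e G-(q-1)(n-1)G_0}\Omega_Y\leq e^{C'K}.$$
Here we used H\"older's inequality, the integrability of $e^{-cG_0}\Omega_Y$ for $c<1$, and $\frac{2}{2-q}(q-1)(n-1)<\frac47$. By Lemma \ref{lem:osc}, $\psi$ is $CK$-controlled in $L^q$.

None of these constants depends on $U$. So $w\leq CK-\e G$ for every $U$, and we may take $U$ so small that $\int_Ue^w\omega_\phi^n\leq\e^n$. Off $U$ we have $\omega_\psi^n=e^w\omega_\phi^n\geq\omega_\phi^n$. Hence $\int e^w\omega_\phi^n\leq V+1$, and the pair is matched.

By \eqref{eq:ref} the function $v=(1-b\e)\psi$ is $\omega_\e$-psh, and $v-\phi\leq w+C\e K$. Lemma \ref{lem:dom} on $Y$ then gives $\psi\leq\phi+C(\e K+\log K)$.

For the entropy, put $f_\phi=\omega_\phi^n/\Omega$. For all $x,y>0$,
$$y\log y-x\log x\leq(y-x)^+(1+\log^+y)+1.$$
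Apply this to $y=f_\psi$ and $x=f_\phi$, and split the integral at $f_\psi=e^L$. This gives
$$H(\psi)-H_\Omega(\phi)\leq C\e^n(1+L)+Ce^{-(q-1)L/2}\|f_\psi\|_q^q+C.$$
Take $L$ to be a large fixed multiple of $K$.
\end{proof}

\begin{proposition}\label{prop:up}
Let $\psi\in\cH$ with $\|\psi\|_\infty\leq K$. There is a $\phi\in\cH_\e$ such that $(\psi,\phi)$ is a matched pair of size $K+C$, and for all $0<r<1$
$$H_\Omega(\phi)\leq H(\psi)+C,\qquad\sup_{E_i}\phi\leq\sup_{B(p_i,r)}\psi+C(\e|\log r|+1).$$
\end{proposition}

\begin{proof}
For $\kappa>0$, choose a smooth invariant volume form $\nu$ on $Y$ with
$$e^{\e G-\psi}\omega_\psi^n\leq\nu\leq e^{\e G-\psi}\omega_\psi^n+\kappa\Omega_Y,$$
and solve $\omega_\phi^n=e^\phi\nu$. At a minimum of $w$ we have $e^\phi\nu\leq\omega_\psi^n\leq e^{\psi-\e G}\nu$, so $w\geq0$. Integrating gives $\sup\phi\leq K+C$. Thus
\begin{equation}\label{eq:up}
\omega_\phi^n\leq e^{-w}\omega_\psi^n+\kappa e^{K+C}\Omega_Y.
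\end{equation}
At a minimum of $\phi-(1-b\e)\psi$, \eqref{eq:ref} gives $\omega_\phi^n\geq2^{-n}\omega_\psi^n+C^{-1}\e^n\Omega_Y$. For small $\kappa$, \eqref{eq:up} then forces $w\leq n\log2$ at this point, so $\phi\geq\psi-n\log2$ there. Hence $\|\phi\|_\infty\leq K+C$, independently of $\kappa$.

For $\kappa$ small, \eqref{eq:up} and $we^{-w}\leq1$ show that the pair is matched. The entropy bound follows from \eqref{eq:up} as well, by dominated convergence, because $x\log^+x$ is nondecreasing and $\Omega_Y/\Omega\in L^q(X)$.

Finally, $\gamma$ vanishes near $E_i$ on the proper transform of each line through $p_i$, so $\phi+g_{p_i}$ is subharmonic there. For small $r$, the maximum principle on the disc $|z|\leq r$ and the inequality $\phi\leq\psi-\e G$ give the last claim. The claim for larger $r$ follows.
\end{proof}

\section{The existence of extremal metrics on blowups}

\subsection{Destabilising potentials}
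Our assumption on $T$ says that it is trivial or maximal on $Y$, so Theorem \ref{thm:path} applies there. The inner products $\langle\cdot,\cdot\rangle_\e$ on $\mft$ converge to that of $X$. The elements $\xi_\e$ are bounded: by \eqref{eq:lower} and \eqref{eq:action},
$$\langle\xi_\e,\eta\rangle_\e=M^Y(0)-M^Y(\eta\cdot0)\leq C(|\eta|+1)\quad\text{for all }\eta\in\mft.$$

\begin{proposition}\label{prop:destab}
Suppose \eqref{eq:path} has no solution on $(Y,\alpha_\e)$ with $s=0$. Then there are $\phi\in\cH_\e$ with $\tau(\phi)$ arbitrarily large which are $C\tau(\phi)$-controlled in $L^2$ and satisfy
$$\sup\phi=0,\qquad M^Y(\phi)\leq C,\qquad\E^Y_\eta(\phi)=0\quad\text{for all }\eta\in\mft.$$
\end{proposition}

\begin{proof}
Normalise the solutions $\phi_s$ by $\sup\phi_s=0$. They satisfy $M_T^Y(\phi_s)+sJ(\phi_s)\leq M^Y(0)\leq C$, so \eqref{eq:lower} gives
$$H^Y(\phi_s)+sJ(\phi_s)\leq C(\tau(\phi_s)+1).$$
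Along a sequence $s\downarrow s_*$ the entropy tends to infinity. Hence $\tau(\phi_s)\to\infty$, and $s\leq C$. For $\phi=\phi_s$ and $\omega_\phi^n=e^F\Omega_Y$, equation \eqref{eq:path} reads
$$\Delta_\phi F=\tr_{\omega_\phi}(\Ric\Omega_Y-s\omega_\e)-\bar S_\e-h^{\xi_\e}_\phi+ns\geq-C(1+\tr_{\omega_\phi}\omega_\e).$$
By Lemma \ref{lem:L2} with $\chi=0$, and Lemma \ref{lem:osc}, $\phi_s$ is $C\tau(\phi_s)$-controlled.

By \eqref{eq:lower} and \eqref{eq:action}, there is a $\zeta\in\mft$ with $|\zeta|\leq C\tau(\phi_s)$ such that every $\E^Y_\eta$ vanishes at $\zeta\cdot\phi_s$. Let $\phi$ be this potential, normalised to have supremum zero. Then $M^Y(\phi)=M_T^Y(\phi)=M_T^Y(\phi_s)\leq C$.

The flow changes potentials by at most $C|\zeta|$, and its Jacobian lies between $e^{-C|\zeta|}$ and $e^{C|\zeta|}$. So $\phi$ is still $C\tau(\phi_s)$-controlled. As $\phi_s$ minimises $M_T^Y+sJ$, we have $J(\phi)\geq J(\phi_s)$. Hence $\tau(\phi_s)\leq C(\tau(\phi)+1)$.
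\end{proof}

\subsection{Stable points}

\begin{proof}[Proof of Theorem \ref{thm:B}(i)]
Suppose the conclusion fails for a sequence $\e\to0$. For each such $\e$, take $\phi$ from Proposition \ref{prop:destab} and then $\psi$ from Proposition \ref{prop:down}. Since $\sup\psi\geq-C$, the comparison of $\E(\psi)$ with $\E^Y(\phi)$ shows that $t_\e=\tau(\psi)$ is uniformly comparable to $\tau(\phi)$, once the latter is large.

We have $\phi[E_i]\geq\psi(p_i)-C(\e t_\e+\log t_\e)$. So Propositions \ref{prop:compare} and \ref{prop:down} give $|\E_\eta(\psi)|\leq C|\eta|(\e^nt_\e+1)$ and
$$M_T(\psi)+n(n-1)\e^{n-1}\sum_ia_i^{n-1}\Big(\psi(p_i)-\frac{\E(\psi)}V\Big)\leq C(\e^nt_\e+\log t_\e).$$
These inequalities are unchanged by adding a constant to $\psi$, so we now take $\sup\psi=0$. Then $\E(\psi)=-Vt_\e$, and $\psi$ is $Ct_\e$-controlled in $L^q$.

With $\e$ fixed, we are free to make $t_\e$ as large as we like. We arrange that $1\leq\log t_\e\leq\e^nt_\e$. By relative K-semistability we can also arrange that $M_T(\psi)\geq-\e^nt_\e$. It follows that
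$$M_T(\psi)\leq C\e t_\e,\qquad\sum_ia_i^{n-1}(\psi(p_i)+t_\e)\leq C\e t_\e.$$
By Lemma \ref{lem:ball}(ii), for all $R\geq C$,
\begin{equation}\label{eq:endpoint}
\sum_ia_i^{n-1}\Big(\sup_{B(p_i,e^{-Rt_\e})}\psi+t_\e\Big)\leq C(\e+R^{-1})t_\e.
\end{equation}

Let $(u^\e_t)_{0\leq t\leq t_\e}$ be the weak geodesic from $0$ to $\psi$. It is $C$-Lipschitz in $t$, and $\max(\psi,-Ct)\leq u_t^\e\leq0$. In particular $\sup u^\e_t=0$. Moreover
$$\E(u_t^\e)=-Vt,\qquad|\E_\eta(u_t^\e)|\leq C|\eta|\e t,\qquad M_T(u^\e_t)\leq M(0)+C\e t.$$
For fixed $t$ the entropy of $u^\e_t$ is therefore bounded. As in \cite{DH,BBJ}, the Arzel\`a--Ascoli theorem gives a subsequence converging in $d_1$, for every $t$, to a geodesic ray $u$. It is a null ray.

By \eqref{eq:convex} and \eqref{eq:endpoint}, for $0\leq t\leq t_\e$,
$$\sum_ia_i^{n-1}\Big(\sup_{B(p_i,e^{-Rt})}u^\e_t+t\Big)\leq C(\e+R^{-1})t+C.$$
The supremum of an $\omega$-psh function over an open ball is lower semicontinuous under $L^1$ convergence. So the same inequality holds for $u_t$, with $\e=0$. Dividing by $t$, and letting $t\to\infty$ and then $R\to\infty$, gives $\sum a_i^{n-1}\wt_{p_i}(u)\leq0$. This is a contradiction.
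\end{proof}

\subsection{Unstable points}
We need a version of the entropy approximation of \cite{BDL} which preserves bounds.

\begin{lemma}\label{lem:smooth}
Let $v$ be a bounded invariant $\omega$-psh function of finite entropy. There are $\psi_k\in\cH$ converging to $v$ in $d_1$, with $H(\psi_k)\to H(v)$ and $\limsup\|\psi_k\|_\infty\leq\|v\|_\infty$.
\end{lemma}

\begin{proof}
Write $\omega_v^n=f\Omega$, and let $v_k$ be the bounded solution of $\omega_{v_k}^n=e^{v_k-v}\min(f,k)\Omega$. By the comparison principle $v\leq v_{k+1}\leq v_k$. The limit $v_\infty$ solves $\omega_{v_\infty}^n=e^{v_\infty-v}\omega_v^n$, so it equals $v$. The entropies converge by dominated convergence, and the suprema by Hartogs' lemma.

Each $v_k$ has bounded density. Approximate this density almost everywhere by uniformly bounded, smooth, positive, invariant densities of the same mass. By Ko\l odziej's stability theorem, the corresponding normalised potentials converge uniformly to $v_k$. A diagonal sequence has the required properties.
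\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}(ii)]
Choose $R$ with $\sum a_i^{n-1}\wt_{p_i,R}(u)=-c<0$. For each $t$, Lemma \ref{lem:smooth} and Hartogs' lemma give a $\psi\in\cH$ with $\|\psi\|_\infty\leq\Lambda t+1$ and
$$\sup_{B(p_i,e^{-Rt}/2)}\psi\leq\sup_{B(p_i,e^{-Rt})}u_t+1,$$
at which $M$, $\E$ and $\E_\eta$ for $|\eta|\leq1$ are within $1$ of their values at $u_t$. Take $\phi$ from Proposition \ref{prop:up}. As $\xi_\e$ is bounded, Proposition \ref{prop:compare} gives
$$M^Y_T(\phi)\leq-n(n-1)c\,\e^{n-1}t+C(\Lambda+R)\e^nt+o(t).$$
So for all small $\e$, $M_T^Y$ is unbounded below. Hence \eqref{eq:path} has no solution with $s=0$.
\end{proof}

\section{Finding stable points}

From now on $T$ is trivial.

\subsection{Uniform bounds on null rays}

\begin{proposition}\label{prop:null}
Let $(X,\alpha)$ be K-semistable. There is a constant $C_0$ such that for all null rays $u$, all $p\in X$ and all $R\geq C_0$,
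$$\wt_p(u)\geq-C_0,\qquad\wt_p(u)\geq\wt_{p,R}(u)-C_0/R.$$
\end{proposition}

\begin{proof}
Constants here are independent of $u$, while $o(t)$ terms may depend on it. We use two standard inequalities for bounded potentials \cite{BBEGZ}, \cite[Appendix]{BBJ}. The first is the quasi-triangle inequality for $I$. The second says that for some $c=c(n)\in(0,1)$,
\begin{equation}\label{eq:holder}
\Big|\int(\psi-\chi)(\omega_v^n-\omega^n)\Big|\leq C\,I(\psi,\chi)^c\max\{I(\psi,0),I(\chi,0),I(v,0)\}^{1-c}.
\end{equation}

For large $t$, use Lemma \ref{lem:smooth} to choose $\chi\in\cH$ with $\sup\chi=0$, $M(\chi)\leq M(0)+1$ and $\tau(\chi)\leq t+1$. We may assume that the means of $\chi$ and $u_t$ over any ball of radius at least $e^{-t^2}$ differ by at most $1$.

Apply Theorem \ref{thm:path} with reference form $\omega_\chi$. K-semistability and \eqref{eq:lower} bound the entropy of the solutions when $s$ is bounded away from zero, so $s_*=0$. Let $\omega_\psi$ be the solution with $s=\beta/4$, where $\sup\psi=0$. The minimising property gives
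$$M(\psi)+\tfrac{s}{n+1}I(\psi,\chi)\leq M(\chi)\leq C.$$
For every $\delta>0$ we also have
$$M(\psi)\geq-\delta J(\psi)-C_\delta\geq-C\delta\big(I(\psi,\chi)+t\big)-C_\delta.$$
Hence $I(\psi,\chi)=o(t)$. For large $t$ it follows that $\tau(\psi)\leq Ct$ and $H(\psi)\leq Ct$. Writing $\omega_\psi^n=e^F\Omega$, the equation reads
$$\Delta_\psi(F+s\chi)=\tr_{\omega_\psi}(\Ric\Omega-s\omega)-\bar S+ns.$$
By Lemmas \ref{lem:L2} and \ref{lem:osc}, $\psi$ is $Ct$-controlled in $L^2$.

Fix $p$ and $R$, and let $\omega_v^n$ be the multiple of $\Omega|_{B(p,e^{-Rt})}$ with mass $V$. By Jensen's inequality and \eqref{eq:skoda}, $I(v,0)\leq\int(\sup v-v)\omega_v^n\leq C(Rt+1)$. So by \eqref{eq:holder}, the means of $\psi$ and $\chi$ over this ball differ by $o(t)$. Lemma \ref{lem:ball}(i) converts means to suprema, giving
$$\sup_{B(p,e^{-Rt})}\psi=(\wt_{p,R}(u)-1)t+o(t).$$
This holds for every $R$, so $\limsup_{t\to\infty}\psi(p)/t\leq\wt_p(u)-1$. The two claims now follow from $\psi(p)\geq-Ct$ and from Lemma \ref{lem:ball}(ii).
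\end{proof}

\subsection{Characterising K-semistability}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Assume (i), and fix $R=4C_0$. By \eqref{eq:convex} and Proposition \ref{prop:null}, every null ray satisfies
$$\wt_p(u)\geq\frac34+\frac1t\Big(\sup_{B(p,e^{-Rt})}u_t-C\Big)\quad\text{for all }t>0.$$
The mean of $u_t$ over $X$ is at least $-C$, because $\sup u_t=0$. Both statements hold with one constant $C$, independent of $u$, $p$ and $t$. Fix $t=6C$.

Partition $X$ into finitely many Borel sets $X_k$ with nonempty interior, so small that $X_k\subset B(p,e^{-Rt})$ for each $p\in X_k$. For $N$ large, choose $N$ distinct points so that the proportion lying in each $X_k$ is at most twice its proportion of the volume. Since $u_t\leq0$,
$$\frac1N\sum_i\sup_{B(p_i,e^{-Rt})}u_t\geq-2C.$$
Thus $\sum\wt_{p_i}(u)\geq N/4$ for every null ray, and Theorem \ref{thm:B} gives (ii).

Clearly (ii) implies (iii). Suppose (i) fails, so that $M+\delta J$ is unbounded below for some $\delta>0$. Then $s_*\geq\delta$ on $X$. The first paragraph of the proof of Proposition \ref{prop:destab}, applied on $X$, gives potentials $\psi$ with
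$$\tau(\psi)\to\infty,\qquad\|\psi\|_\infty\leq C\tau(\psi),\qquad M(\psi)\leq-c\,\tau(\psi)$$
for some $c>0$. For any points and weights, Propositions \ref{prop:up} and \ref{prop:compare} produce $\phi\in\cH_\e$ with $M^Y(\phi)\leq(-c+C\e^{n-1})\tau(\psi)+C$. So $M^Y$ is unbounded below for all small $\e$, and (iii) fails.

Finally, assume (i) and let $X$ be projective. For a null ray $u$, put
$$Z_u=\{p\in X:\wt_{p,R}(u)\leq3/4\}.$$
Outside $Z_u$ we have $\wt_p(u)\geq1/2$. The potentials $u_t$ are convex in $t$ and nonpositive, so they decrease. As $\sup u_t=0$, the limit $u_\infty$ is $\omega$-psh. At $p\in Z_u$, \eqref{eq:convex} gives $\sup_{B(p,e^{-Rt})}u_\infty\leq C-t/4$ for all $t$. That is,
$$u_\infty\leq(8R)^{-1}\log|z|^2+C\quad\text{near }p.$$
So with $k=8nR$, the function $e^{-ku_\infty}$ is not integrable near any point of $Z_u$.

Fix a line bundle $L_1$ with a metric of curvature greater than $k\omega$, and a very ample line bundle $L_2$. Put $L=K_X+L_1+nL_2$, which is independent of $u$. By Nadel vanishing and Castelnuovo--Mumford regularity, the twist of $L$ by the multiplier ideal of $ku_\infty$ is globally generated. Hence $Z_u$ lies in the zero set of a nonzero section of $L$.

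Let $m=h^0(X,L)$. For a Zariski general $N$-tuple, no nonzero section of $L$ vanishes at $m$ of the points. Then every null ray satisfies
$$\sum_i\wt_{p_i}(u)\geq(N-m)/2-C_0m.$$
This is positive once $N>(2C_0+1)m$, and Theorem \ref{thm:B} applies.
\end{proof}

\subsection{Applications to Fano manifolds}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The Mabuchi functional is bounded below by \cite{Li17}, so Theorem \ref{thm:B} applies. Let $u$ be a null ray. We first show that it comes from a valuation.

By \cite{Li22}, a ray of finite Mabuchi slope is the maximal ray of a non-Archimedean potential $\phi$ of finite energy, and $M^{\rm NA}(\phi)$ is at most the slope. Here $\sup\phi=0$ and $E^{\rm NA}(\phi)=-1$. The definition of $\phi$ through Lelong numbers \cite{BBJ} gives
$$\wt_p(u)=1+\lim_{c\to\infty}\phi(c\operatorname{ord}_p).$$
For a valuation $v$, write $A_X(v)$ for the log discrepancy, and $S_X(v)$ and $\lambda(v)$ for the expected and maximal orders of vanishing. In the anticanonical class,
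$$0\geq M^{\rm NA}(\phi)=\int\big(A_X(v)-E^{\rm NA}(\phi)+\phi(v)\big)\MA(\phi).$$
By \cite{BJ}, $E^{\rm NA}(\phi)-\phi(v)\leq S_X(v)$, with equality only if $\phi$ is, up to a constant, the potential of the filtration defined by $v$. K-semistability gives $S_X(v)\leq A_X(v)$ \cite{BlJ}. So $\phi$ is such a potential, for a valuation with
$$A_X(v)=S_X(v)=\lambda(v)-1.$$

This valuation computes the stability threshold $\delta(X)=1$. By \cite{LXZ}, it is quasi-monomial and the associated graded anticanonical ring is finitely generated. Choose sections $\sigma_j$ of $-k_jK_X$ inducing generators. Then $\phi=\max_jk_j^{-1}(\log|\sigma_j|+v(\sigma_j))-\lambda(v)$, so
\begin{equation}\label{eq:fano}
\wt_p(u)=1-\lambda(v)+\max\{v(\sigma_j)/k_j:\sigma_j(p)\neq0\}.
\end{equation}

Consider valuations $v'$ close to $v$ in a monomial cone whose dimension is the rational rank of $v$. They have the same graded ring, with the same generators \cite{LX}. The functions $v'(\sigma_j)$ are linear in $v'$ with integer coefficients, so the set of $j$ maximising $v'(\sigma_j)/k_j$ is constant near $v$. The function $A_X-S_X$ is linear near $v$, nonnegative, and zero at $v$. So it vanishes near $v$.

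Fujita's inequality $S_X\leq\frac n{n+1}\lambda$ for divisorial valuations \cite{Fu} passes to $v$ by continuity, and gives $\lambda(v)\leq n+1$. So \eqref{eq:fano} shows that $\wt_p(u)\geq-n$ for all $p$.

Now fix a nearby divisorial $v'$. It induces a special test configuration with vanishing Futaki invariant \cite{BX}, whose central fibre is K-semistable \cite{LWX}. Let $Z_{v'}\subsetneq X$ be the closed set of points whose Hilbert--Mumford weight for this test configuration differs from the generic one. It is the common zero set of the maximising $\sigma_j$. By \eqref{eq:fano}, $\wt_p(u)=1$ for $p\notin Z_{v'}$.

By \cite{ABHLX,AHR}, the group $\Gamma=\Aut(X_0)$ is reductive, and the fibre of the K-moduli stack over the point $[X_0]$ of the moduli space is $[W/\Gamma]$, with $W$ affine. Fix $x\in W$ representing $X$. Our test configuration is a map $[\mathbb C/\mathbb C^*]\to[W/\Gamma]$ sending $1$ to $x$. It is therefore induced by a one-parameter subgroup of $\Gamma$, and depends only on its class under conjugation by the associated parabolic subgroup. These classes form countably many flag varieties, each of dimension at most $d$.

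The sets $Z_{v'}$ thus belong to countably many algebraic families of dimension at most $d$. In each family, the $(d+1)$-tuples lying in a single member form a constructible set of dimension at most $d+(d+1)(n-1)<(d+1)n$. So a very general $N$-tuple has at most $d$ points in any $Z_{v'}$. For such a tuple, every null ray satisfies
$$\sum_i\wt_{p_i}(u)\geq(N-d)-nd>0,$$
and Theorem \ref{thm:B} gives the result.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABHLX} J. Alper, H. Blum, D. Halpern-Leistner and C. Xu, \emph{Reductivity of the automorphism group of K-polystable Fano varieties}. Invent. Math. 222 (2020).

\bibitem{AHR} J. Alper, J. Hall and D. Rydh, \emph{A Luna \'etale slice theorem for algebraic stacks}. Ann. of Math. 191 (2020).

\bibitem{AP1} C. Arezzo and F. Pacard, \emph{Blowing up and desingularizing constant scalar curvature K\"ahler manifolds}. Acta Math. 196 (2006).

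\bibitem{AP2} C. Arezzo and F. Pacard, \emph{Blowing up K\"ahler manifolds with constant scalar curvature II}. Ann. of Math. 170 (2009).

\bibitem{APS} C. Arezzo, F. Pacard and M. Singer, \emph{Extremal metrics on blowups}. Duke Math. J. 157 (2011).

\bibitem{BB} R. Berman and B. Berndtsson, \emph{Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics}. J. Amer. Math. Soc. 30 (2017).

\bibitem{BBEGZ} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{K\"ahler--Einstein metrics and the K\"ahler--Ricci flow on log Fano varieties}. J. Reine Angew. Math. 751 (2019).

\bibitem{BBJ} R. Berman, S. Boucksom and M. Jonsson, \emph{A variational approach to the Yau--Tian--Donaldson conjecture}. J. Amer. Math. Soc. 34 (2021).

\bibitem{BDL} R. Berman, T. Darvas and C. H. Lu, \emph{Convexity of the extended K-energy and the large time behavior of the weak Calabi flow}. Geom. Topol. 21 (2017).

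\bibitem{BK} Z. B\l ocki and S. Ko\l odziej, \emph{On regularization of plurisubharmonic functions on manifolds}. Proc. Amer. Math. Soc. 135 (2007).

\bibitem{BlJ} H. Blum and M. Jonsson, \emph{Thresholds, valuations, and K-stability}. Adv. Math. 365 (2020).

\bibitem{BX} H. Blum and C. Xu, \emph{Uniqueness of K-polystable degenerations of Fano varieties}. Ann. of Math. 190 (2019).

\bibitem{BJ} S. Boucksom and M. Jonsson, \emph{A non-Archimedean approach to K-stability}, I and II. Ann. Inst. Fourier 75 (2025) and J. Reine Angew. Math. 805 (2023).

\bibitem{BJT} S. Boucksom, M. Jonsson and A. Trusiani, \emph{Weighted extremal K\"ahler metrics on resolutions of singularities}. arXiv:2412.06096.

\bibitem{CC} X. Chen and J. Cheng, \emph{On the constant scalar curvature K\"ahler metrics}, I and II. J. Amer. Math. Soc. 34 (2021).

\bibitem{DH} T. Darvas and W. He, \emph{Geodesic rays and K\"ahler--Ricci trajectories on Fano manifolds}. Trans. Amer. Math. Soc. 369 (2017).

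\bibitem{DS} R. Dervan and L. M. Sektnan, \emph{Extremal K\"ahler metrics on blowups}. arXiv:2110.13579.

\bibitem{DGG} E. Di Nezza, V. Guedj and H. Guenancia, \emph{Families of singular K\"ahler--Einstein metrics}. J. Eur. Math. Soc. 25 (2023).

\bibitem{Fu} K. Fujita, \emph{Uniform K-stability and plt blowups of log Fano pairs}. Kyoto J. Math. 59 (2019).

\bibitem{GL} V. Guedj and C. H. Lu, \emph{Quasi-plurisubharmonic envelopes 3: solving Monge--Amp\`ere equations on hermitian manifolds}. J. Reine Angew. Math. 800 (2023).

\bibitem{GZ} V. Guedj and A. Zeriahi, \emph{Degenerate complex Monge--Amp\`ere equations}. EMS Tracts in Mathematics 26 (2017).

\bibitem{GPT} B. Guo, D. H. Phong and F. Tong, \emph{On $L^\infty$ estimates for complex Monge--Amp\`ere equations}. Ann. of Math. 198 (2023).

\bibitem{He} W. He, \emph{On Calabi's extremal metric and properness}. Trans. Amer. Math. Soc. 372 (2019).

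\bibitem{Ko} S. Ko\l odziej, \emph{H\"older continuity of solutions to the complex Monge--Amp\`ere equation with the right-hand side in $L^p$: the case of compact K\"ahler manifolds}. Math. Ann. 342 (2008).

\bibitem{Li17} C. Li, \emph{Yau--Tian--Donaldson correspondence for K-semistable Fano manifolds}. J. Reine Angew. Math. 733 (2017).

\bibitem{Li22} C. Li, \emph{Geodesic rays and stability in the cscK problem}. Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

\bibitem{LWX} C. Li, X. Wang and C. Xu, \emph{Algebraicity of the metric tangent cones and equivariant K-stability}. J. Amer. Math. Soc. 34 (2021).

\bibitem{LX} C. Li and C. Xu, \emph{Stability of valuations: higher rational rank}. Peking Math. J. 1 (2018).

\bibitem{LXZ} Y. Liu, C. Xu and Z. Zhuang, \emph{Finite generation for valuations computing stability thresholds and applications to K-stability}. Ann. of Math. 196 (2022).

\bibitem{SD} Z. Sj\"ostr\"om Dyrefelt, \emph{CscK metrics on birational models of projective varieties}. arXiv:2608.03572.

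\bibitem{St} J. Stoppa, \emph{Unstable blowups}. J. Algebraic Geom. 19 (2010).

\bibitem{Sz1} G. Sz\'ekelyhidi, \emph{On blowing up extremal K\"ahler manifolds}. Duke Math. J. 161 (2012).

\bibitem{Sz2} G. Sz\'ekelyhidi, \emph{Blowing up extremal K\"ahler manifolds II}. Invent. Math. 200 (2015).

\bibitem{TZ} G. Tian and K. Zhang, \emph{On the geometry of K-semistable manifolds}. arXiv:2612.01921.

\bibitem{To} V. Tosatti, \emph{The K-energy on small deformations of constant scalar curvature K\"ahler manifolds}. Advances in geometric analysis, Adv. Lect. Math. 21 (2012).

\bibitem{Tr} A. Trusiani, \emph{A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations}. arXiv:2605.30063.

\end{thebibliography}
\end{document}
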